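\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[centering,text={15.5cm,23cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
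\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sM}{\mathscr M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fV}{\mathfrak V}
\newcommand{\bS}{\mathbf S}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\btau}{{\boldsymbol\tau}}
\newcommand{\brho}{{\boldsymbol\rho}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\virt}{\mathrm{virt}}
\newcommand{\spl}{\mathrm{spl}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Splitting of Gromov--Witten invariants with arbitrary gluing strata}
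\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a splitting formula for the punctured Gromov--Witten classes of a log smooth target whose gluing strata are arbitrary, possibly singular, toroidal varieties. This extends Wu's formula for toric gluing strata. We also determine which insertions at the nodes are needed: a system of insertions gives a splitting formula for all targets if and only if it spans the pure cohomology of every open stratum. As a consequence, we find the exact range of the formula without insertions, and we show that intersection cohomology always suffices while ordinary cohomology does not.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Li's degeneration formula \cite{Li} computes the Gromov--Witten invariants of a smooth variety from a degeneration into two components meeting along a smooth divisor $D$. The curves on the two sides are matched by a K\"unneth decomposition of the diagonal of $D$. For a general log smooth target $X\to B$, the decomposition theorem \cite{ACGS1} and the theory of punctured maps \cite{ACGS2} reduce the corresponding problem to the study of a finite morphism
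\[
\delta:\sM(X/B,\btau)\longrightarrow\prod_{i=1}^r\sM(X/B,\btau_i),
\]
which cuts a map of tropical type $\btau$ at a set of nodes. Each of these nodes is confined to a closed stratum of $X$, its \emph{gluing stratum}.

Wu \cite[Theorem 1.6]{Wu} computed the pushforward of the virtual class under $\delta$ when all gluing strata are toric. The answer is a linear combination of products of virtual classes of more degenerate types. Unlike Li's formula, it has no insertions at the nodes.

In this paper we prove a splitting formula for arbitrary gluing strata, and we determine exactly which insertions it needs (Theorem \ref{main}). They are the lowest weight classes of the open strata. This accounts for the difference between the two formulas above: all the cohomology of a smooth projective $D$ has lowest weight, whereas a torus has no such class in positive degree.

\subsection{The main results}
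Let $B=\Spec(Q_B\to\CC)$ be a log point, with $Q_B$ a toric monoid, and put $M_B=Q_B^{\gp}$. For a stratum of $X$ with cone $\sigma\in\Sigma(X)$, let $V_\sigma^\circ$ be the open stratum, $V_\sigma$ its closure and $M_\sigma$ the lattice of linear functions on $\sigma$. We regard $V_\sigma$ as a toroidal variety with interior $V^\circ_\sigma$.

By a \emph{type} we mean a decorated global type that is realizable over $B$, in the sense of \cite{ACGS2}. We abbreviate $\sM(X/B,\btau)$ to $\sM_\btau$. Fix a type $\btau$ and a nonempty set $\bS$ of its edges. Cutting each $p\in\bS$ into two legs $p^+,p^-$ produces types $\btau_1,\dots,\btau_r$. Let $\bH$ be the set of these new legs. For an edge or leg $h$ with cone $\sigma(h)$ we put $V_h=V_{\sigma(h)}$. The gluing strata are the varieties $V_p=V_{p^\pm}$.

\begin{assumption}\label{assumption}
The morphism $X\to B$ is projective, integral and log smooth. The log structure of $X$ is Zariski and $\ol\cM_X^{\gp}$ is generated by global sections. If $p\in\bS$ lies on a cycle of the graph of $\btau$, then $M_B$ is a direct summand of $M_{\sigma(p)}$.
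\end{assumption}

Nothing is assumed about the varieties $V_p$. The last condition is automatic if $X$ is reduced, if $Q_B=0$, or if the graph is a tree. It is not stated in \cite{Wu}, but Example \ref{nonreduced} shows that a condition of this kind is needed even when the gluing stratum is a point.

We treat two theories at once, both with rational coefficients. Either $H^*$ is singular cohomology and $H_*$ is Borel--Moore homology, or $H^*$ and $H_*$ are Chow groups. The \emph{pure cohomology} $PH^*(V^\circ)$ of a smooth quasi-projective variety $V^\circ$ is the image in $H^*(V^\circ)$ of the cohomology of a smooth projective compactification. It equals $\bigoplus_nW_nH^n(V^\circ)$ in the first theory and $A^*(V^\circ)$ in the second.

\begin{definition}
An \emph{insertion system} on a toroidal variety $V$ is a choice, for each closed stratum $V_\sigma\subseteq V$ including $V$ itself, of a toroidal resolution $\wh V_\sigma\to V_\sigma$ and a finite-dimensional graded subspace $K_\sigma\subseteq H^*(\wh V_\sigma)$. It is \emph{complete} if every restriction map
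\[
K_\sigma\longrightarrow PH^*(V_\sigma^\circ)
\]
is surjective.
\end{definition}

Let $\cT$ be the finite set of isomorphism classes of tuples $\brho=(\brho_1,\dots,\brho_r)$ of types with contraction morphisms $\brho_i\to\btau_i$ and with all $\sM_{\brho_i}$ nonempty. Put $\Aut\brho=\prod_i\Aut(\brho_i/\btau_i)$, and let $j_\brho:\prod_i\sM_{\brho_i}\to\prod_i\sM_{\btau_i}$ be the induced finite morphism. Write $\sigma_\brho(h)$ for the cone of the leg $h$ in $\brho$. A tensor $c\in\bigotimes_{h\in\bH}K_{\sigma_\brho(h)}$ defines a class
\[
\langle\brho;c\rangle\in H_*\Big(\prod_i\sM_{\brho_i}\Big),
\]
which is a sum of exterior products of classes on the factors (Definition \ref{decorated}). If $c$ comes from the strata $V_\sigma$ themselves, this class is $\ev^*c\cap\prod_i[\sM_{\brho_i}]^{\virt}$.

\begin{theorem}\label{main}
\leavevmode
\begin{enumerate}
\item Suppose that Assumption \ref{assumption} holds, and fix a complete insertion system on each gluing stratum. Then
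\begin{equation}\label{maineq}
\delta_*[\sM_\btau]^{\virt}=\sum_{\brho\in\cT}\frac1{|\Aut\brho|}\,j_{\brho*}\langle\brho;c_\brho\rangle,
\qquad c_\brho\in\bigotimes_{h\in\bH}K_{\sigma_\brho(h)}.
\end{equation}
The tensors $c_\brho$ are computed from a generic displacement vector by the finite recursion \eqref{recursion}, \eqref{coefficient}. They depend on $\brho$ only through its evaluation cone, the face given by the $\btau_i$, and the tropical evaluation maps.
\item Conversely, let $V$ be a toroidal variety with an insertion system that is not complete. Then there are a target $X$ over the standard log point and a genus zero type $\btau$ with one edge, satisfying Assumption \ref{assumption}, such that the gluing stratum is a closed stratum of $V$ and \eqref{maineq} fails for every choice of the $c_\brho$.
\end{enumerate}
\end{theorem}

Complete systems always exist in singular cohomology. In Chow theory they exist exactly when the open strata have finite-dimensional Chow groups. Theorem \ref{generalclosed} gives a formula in Chow groups without this restriction, with Gysin maps in place of insertions. Theorem \ref{withinsertions} allows logarithmic insertions at the other legs, so that \eqref{maineq} can be iterated.

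Say that an insertion system \emph{splits} $V$ if a formula \eqref{maineq} exists whenever Assumption \ref{assumption} holds and all gluing strata are closed strata of $V$. Theorem \ref{main} says that a system splits $V$ if and only if it is complete. Three choices are of particular interest.

\begin{corollary}\label{threecases}
Let $V$ be a toroidal variety.
\begin{enumerate}
\item The system $K_\sigma=\QQ\cdot1$, which gives formulas without insertions, splits $V$ in homology if and only if $W_nH^n(V_\sigma^\circ)=0$ for all $\sigma$ and all $n>0$. It splits $V$ in Chow groups if and only if $A^n(V_\sigma^\circ)=0$ for all $\sigma$ and all $n>0$. If each $V_\sigma^\circ$ is an open subset of an affine space, it splits $V$ with integers $c_\brho$.
\item The intersection cohomology groups $IH^*(V_\sigma)$, embedded in $H^*(\wh V_\sigma)$ by the decomposition theorem, split $V$ in homology.
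\item The images of the ordinary cohomology groups $H^*(V_\sigma)$ split $V$ in homology if $V$ is simplicial. They do not split a certain threefold with four ordinary double points.
\end{enumerate}
\end{corollary}

The last sentence of (1) covers toric varieties. It also covers $\ol M_{0,n}$, wonderful compactifications of essential hyperplane arrangements and Bott--Samelson varieties, with their usual boundaries.

The recursion starts from a closed formula. When the singularities of the gluing strata lie in toric fibers, that formula is itself a sum over types.

\begin{theorem}\label{closed}
Suppose that Assumption \ref{assumption} holds and that each $V_p$ is the toric variety bundle associated with a torus torsor over a smooth toroidal variety $U_p$, with the induced boundary. The fiber or the base may be a point. Let $D_j$, $j\in J$, be the boundary components of $U=\prod_pU_p$, and let $\Delta_I$ be the diagonal of $D_I=\bigcap_{j\in I}D_j$. For a generic displacement vector, the following holds in Chow groups:
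\begin{equation}\label{closedeq}
\delta_*[\sM_\btau]^{\virt}=\sum_{\brho\in\cT}\ \sum_{I\subseteq J}\frac{m_{\brho,I}}{|\Aut\brho|}\,j_{\brho*}\,\Delta_I^!\Big(\prod_{i=1}^r[\sM_{\brho_i}]^{\virt}\Big).
\end{equation}
The integers $m_{\brho,I}$ are the signed sums of lattice indices \eqref{typemult}. If all $U_p$ are points, \eqref{closedeq} is Wu's formula.
\end{theorem}

Integrating \eqref{maineq} gives a numerical formula.

\begin{corollary}
In the situation of Theorem \ref{main}(1), write $c_\brho=\sum_\nu c_{\brho,\nu,1}\otimes\dots\otimes c_{\brho,\nu,r}$, grouping the legs according to the types $\brho_i$. Let $\beta_i\in H^*(X^{|\bP_i|})$, where $\bP_i$ is the set of legs of $\btau$ lying on $\btau_i$. Then, with Koszul signs,
\[
\int_{[\sM_\btau]^{\virt}}\ev^*(\beta_1\boxtimes\dots\boxtimes\beta_r)
=\sum_{\brho\in\cT}\sum_\nu\frac{\pm1}{|\Aut\brho|}\prod_{i=1}^r\int_{\langle\brho_i;c_{\brho,\nu,i}\rangle}\ev^*\beta_i .
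\]
\end{corollary}

\subsection{Idea of the proof and structure of the paper}
Section \ref{background} recalls that $\delta_*[\sM_\btau]^{\virt}$ is the virtual pullback of a cycle on a toroidal Artin stack. For toric gluing strata, Wu moves this cycle into the boundary by a one-parameter subgroup. A general stratum has no such subgroup.

In Section \ref{displacement} we write the class of the logarithmic diagonal in terms of ordinary diagonals and piecewise linear functions. We then displace the functions and leave the diagonals fixed. This gives a rule of Fulton--Sturmfels type on toroidal stacks.

In Section \ref{proof} we apply the rule on a resolution of the gluing strata. An insertion that vanishes on an open stratum comes from the boundary, and can be exchanged for more degenerate types. Repeating this leaves only pure classes. The open strata of the resolution are torus torsors over the original ones, so they carry no new pure classes, and the formula descends from the resolution.

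In Section \ref{necessity} we prove the converse, with a target whose splitting class detects the diagonal of a resolution of $V$. Appendix \ref{appendix} collects the facts about pure cohomology that we use.

\subsection{Other approaches}
The closest earlier result is \cite{Wu}, and the use of a generic displacement vector comes from there and from Fulton--Sturmfels \cite{FS}. Carocci, Monin and Nabijou \cite{CMN} extended the displacement rule to toric variety bundles. Gross \cite{Gr} proved a gluing formula for punctured maps under transversality and flatness hypotheses, which recovers the formulas of \cite{Li,KLR}. The integer $m_\btau$ below is his tropical multiplicity.

For simple normal crossings degenerations, Ranganathan \cite{Ra} and Maulik--Ranganathan \cite{MR1} proved degeneration formulas using expanded targets. These involve exotic insertions, which live on blowups of a product of evaluation spaces and are reconstructed from non-exotic ones in \cite{MR2}. Parker \cite{Pa} has a gluing formula for exploded manifolds. Herr, Holmes and Spelier \cite{HHS} proved splitting and loop theorems for pierced maps to smooth targets, with a numerical form at a separating node after a log alteration of the target. Johnston \cite{Jo} expressed the punctured classes of a log modification of a simple normal crossings pair through degenerate types of the pair, decorated by tautological classes. Section \ref{reduction} shares with \cite{MR2,Jo} the idea of exchanging insertions for strata. To our knowledge, the characterization of the necessary insertions and the failure of ordinary cohomology are new.

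Cutting out a diagonal by piecewise linear functions goes back to Allermann--Rau \cite{AR}, and such functions are used to compute strict transforms in \cite{MoR}. Triviality of the Chow groups of the open strata appears in Schock's work on tropical compactifications \cite{Sc}.

\subsection{Conventions}
We work over $\CC$. Fiber products of log stacks are fine and saturated. Chow groups of Artin stacks are those of \cite{Kr}. Refined Gysin maps, Chern classes and virtual pullbacks commute with each other and with projective pushforward \cite[Chapter 6]{Fu}, \cite{Kr}, \cite[\S4]{Ma}. We use this freely, together with the compatibility of Gysin maps with cycle classes \cite[Chapter 19]{Fu}. Pushforwards along closed embeddings are often omitted.

A \emph{toroidal stack} is an algebraic stack $Y$ that is log smooth over $\CC$ with its trivial log structure. It is normal and Cohen--Macaulay, and its interior $Y^\circ$ is dense. We identify sections of $\ol\cM_Y^{\gp}$ with integral conewise linear functions, and with Cartier divisors supported on the boundary. On any log stack, $\cL_f$ denotes the $\GG_m$-torsor of lifts to $\cM^{\gp}$ of a section $f$ of $\ol\cM^{\gp}$.

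A \emph{toroidal variety} is a connected projective toroidal scheme with Zariski log structure and globally generated $\ol\cM^{\gp}$. The closed strata of $X$, and of any toroidal variety, are toroidal varieties. A \emph{resolution} is a projective log modification with smooth source. It exists, and can be taken to be the log blowup of an ideal \cite[Chapter II, Theorem $11^*$]{KKMS}.

\section{Punctured invariants and the gluing formalism}\label{background}

\subsection{Punctured Gromov--Witten invariants}
Let $\cX=\cA_X\times_{\cA_B}B$ be the relative Artin fan, and let $\fM_\btau$ be the stack of basic punctured maps to $\cX$ marked by $\btau$. Let $\fM^{\ev}_\btau$ parametrize such maps together with a lift to $X$ along the section of each edge and leg of $\btau$. It is smooth over $\fM_\btau$. Put
\[
Y=\prod_{i=1}^r\fM^{\ev}_{\btau_i}.
\]
We use the following results of \cite{ACGS2}, in the form given in \cite[Theorem 2.3, Remark 2.11, Corollary 2.12, \S4.3]{Wu}.

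\begin{theorem}\label{recall}
\leavevmode
\begin{enumerate}
\item The morphism $\varepsilon:\sM_\btau\to\fM^{\ev}_\btau$ has a perfect obstruction theory, and $[\sM_\btau]^{\virt}=\varepsilon^![\fM_\btau^{\ev}]$. The morphism $\delta$ is the base change of a finite representable morphism $\delta':\fM^{\ev}_\btau\to Y$, compatibly with the obstruction theories.
\item Near a point of type $\boldsymbol\omega$, the stack $\fM_\btau$ is smooth over the closed stratum given by the face $\btau$ in the Artin cone of the basic cone of $\boldsymbol\omega$.
\item A contraction $\boldsymbol\omega\to\btau$ induces a finite morphism $\fM^{\ev}_{\boldsymbol\omega}\to\fM^{\ev}_\btau$. It has degree $|\Aut(\boldsymbol\omega/\btau)|$ onto the closure of the locus of type $\boldsymbol\omega$. The stack $\sM_{\boldsymbol\omega}$ and its obstruction theory are obtained from $\sM_\btau$ by base change.
\end{enumerate}
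\end{theorem}

By (2), the stacks $\fM_\btau$ and $\fM^{\ev}_\btau$ have toroidal structures whose interior is the locus of type exactly $\btau$. We always use these structures, in particular on $Y$. Evaluation at an edge or leg $h$ sends the locus of type $\brho$ to $V^\circ_{\sigma_\brho(h)}$. In particular, it is a log morphism $\ev_h:Y\to V_h$.

\begin{definition}\label{decorated}
Let $\boldsymbol\omega$ be a type, let $\wh W$ be a resolution of the product of the $V_{\sigma_{\boldsymbol\omega}(h)}$ over some set of legs $h$, and let $\gamma\in H^*(\wh W)$. Let $\wh\fM\subseteq\fM^{\ev}_{\boldsymbol\omega}\times\wh W$ be the closure of the graph of the evaluation map on the interior. With $\pi$ the projection to $\sM_{\boldsymbol\omega}$, define
\[
\langle\boldsymbol\omega;\gamma\rangle=\pi_*\big(\ev^*\gamma\cap\varepsilon^![\wh\fM]\big)\in H_*(\sM_{\boldsymbol\omega}).
\]
For a tuple $\brho$, apply the same construction to $\prod_i\fM^{\ev}_{\brho_i}$.
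\end{definition}

By the projection formula, $\wh\fM$ may be replaced by any projective birational model of $\fM^{\ev}_{\boldsymbol\omega}$ that maps to $\wh W$. If $c=c_1\otimes\dots\otimes c_r$, then $\langle\brho;c\rangle$ is the exterior product of the classes $\langle\brho_i;c_i\rangle$, up to the Koszul sign.

\subsection{The gluing formalism}
The \emph{evaluation cone} $\wt\brho_i$ parametrizes tropical maps of type $\brho_i$ with a chosen point on each leg in $\bH$ \cite[Definition 2.5]{Wu}. Put $\wt\brho=\prod_i\wt\brho_i$. This cone has the face $\wt\btau_{\spl}=\prod_i\wt\btau_i$. The cone of $Y$ at a point of type $\brho$ is the quotient
\[
C_\brho=\wt\brho/\wt\btau_{\spl}.
\]
The next statement is the gluing theorem of \cite[\S5]{ACGS2}, in the form of \cite[Proposition 2.4, Remark 2.11, Lemmas 2.6 and 2.13]{Wu}.

\begin{theorem}\label{gluing}
There is an fs log stack $\wt Y$ with the same underlying stack as $Y$. Near a point of type $\brho$, it is strict and smooth over the closed stratum of $\wt\btau_{\spl}$ in the Artin cone of $\wt\brho$. For $h\in\bH$ a leg of $\btau_i$, there is a log evaluation map $\ev_h:\wt Y\to X$ lying over the $i$-th structure map $\wt Y\to B$. The morphism $\delta'$ identifies $\fM^{\ev}_\btau$ with the reduced underlying stack of
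\begin{equation}\label{fiberproduct}
\wt Y\times_{\prod_{p\in\bS}X\times X}\prod_{p\in\bS}X.
\end{equation}
\end{theorem}

The products in \eqref{fiberproduct} are absolute. They give the same result as products over $B$, because the graph of $\btau$ is connected and so matching the evaluations forces the $r$ maps to $B$ to agree. Note that $\cM_Y^{\gp}$ is the subsheaf of $\cM_{\wt Y}^{\gp}$ of sections whose tropicalization vanishes on $\wt\btau_{\spl}$.

\subsection{Two properties of the evaluation maps}
In this subsection $h$ runs over all edges and legs of the $\btau_i$. Since $X\to B$ is integral, the maps $M_B\to M_{\sigma(h)}$ are injective.

\begin{lemma}\label{logsmooth}
The morphism $Y\to\prod_hV_h$ is log smooth.
\end{lemma}

\begin{proof}
Let $\cV_h\subseteq\cX$ be the closed stratum of $\sigma(h)$ and let $\cA_h$ be the Artin fan of $V_h$. For a cone $\sigma\supseteq\sigma(h)$, put $F=\sigma^\vee\cap\sigma(h)^\perp\cap M_\sigma$. On the chart of $\sigma$, the morphism $\cV_h\to\cA_h$ is
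\[
[\Spec\CC[F]/\Hom(M_\sigma/M_B,\GG_m)]\longrightarrow[\Spec\CC[F]/\Hom(F^{\gp},\GG_m)].
\]
As $F^{\gp}\cap M_B=0$, the map of groups is surjective. Thus $\cV_h\to\cA_h$ is a gerbe, and its diagonal is smooth. With $\fM=\prod_i\fM_{\btau_i}$, it follows that
\[
Y=\fM\times_{\prod\cV_h}\prod V_h\longrightarrow\fM\times_{\prod\cA_h}\prod V_h
\]
is strict and smooth. The target is log smooth over $\prod V_h$, because $\fM$ is log smooth over $\CC$ and the $\cA_h$ are log \'etale over $\CC$.
\end{proof}

Let $\TT_i$ be the fiber product over $\Hom(M_B,\GG_m)$ of the tori $\Hom(M_{\sigma(h)},\GG_m)$, for $h$ in $\btau_i$. Put $\TT=\prod_i\TT_i$, and write its elements as $g=(g_h)$.

\begin{lemma}\label{action}
The group $\TT$ acts on the log stacks $\wt Y$ and $Y$, and the morphisms $Y\to V_h$ are invariant. If $h\in\bH$ and $m$ is a local section of $\cM_X^{\gp}$ with image $\ol m\in M_{\sigma(h)}$, then $g^*\ev_h^\flat(m)=g_h(\ol m)\cdot\ev_h^\flat(m)$.
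\end{lemma}

\begin{proof}
The rule $m\mapsto g_h(\ol m)m$ is an automorphism of the log structure $\cM_X|_{V_h}$, since sections with $\ol m\ne0$ map to zero in $\cO_{V_h}$. It is the identity on the characteristic sheaf and on the toroidal log structure of $V_h$. It lies over the analogous automorphism $g_B$ of $B$, which is the same for all $h$ in $\btau_i$.

An object of $\fM^{\ev}_{\btau_i}$ consists of a log scheme $S\to B$, a punctured curve over $S$ with a map to $\cA_X$ over $\cA_B$, and lifts to $X$ over $B$ along the sections $h$. Compose $S\to B$ with $g_B$, and compose the lift along $h$ with $g_h$. These automorphisms commute with the maps to the Artin fans, because they act trivially on characteristic sheaves. So the result is again an object of $\fM^{\ev}_{\btau_i}$. The log curve is unchanged, and all the assertions follow.
\end{proof}

From now on we replace $Y$ by an open substack of finite type which contains the image of $\prod_i\sM_{\btau_i}$ and meets only strata with types in $\cT$. Only the vector fields of the $\TT$-action will be used.

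\section{A Fulton--Sturmfels formula for toroidal stacks}\label{displacement}

Let $U$ be a smooth toroidal variety with boundary components $D_j$, $j\in J$. For $I\subseteq J$, let $\Delta_I:D_I\to D_I\times D_I$ be the diagonal of $D_I=\bigcap_{j\in I}D_j$, with $D_\varnothing=U$. For a stack $F$ over $U\times U$, let $F_\Delta$ be the scheme-theoretic preimage of the diagonal. We write $x_j$ and $y_j$ for the pullbacks of $D_j$ from the two factors.

\begin{setting}\label{setting}
In this section $Y$ is any toroidal stack of finite type with affine stabilizers, with a log smooth morphism $(a,b):Y\to U\times U$. Let $Z=Y\times_{U\times U}U$ be the fs fiber product, which is toroidal and maps to $Y_\Delta$. We are given sections $\ell_1,\dots,\ell_k$ of $\ol\cM_Y^{\gp}$ and trivializations $\chi_i$ of $\cL_{\ell_i}$ over $Y_\Delta$. We assume that $d\log\chi_1,\dots,d\log\chi_k$ are linearly independent at every point of a smooth chart of $Z$. Put
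\[
Z^1=\{a=b,\ \chi_1=\dots=\chi_k=1\}\subseteq Y^\circ .
\]
\end{setting}

Our aim is to compute the class of the closure $\ol{Z^1}$.

\begin{definition}\label{generic}
A \emph{displacement vector} is a tuple
\[
\fV=\big((s_j,t_j)_{j\in J},\,v_1,\dots,v_k\big)\in(\QQ_{>0}^2)^J\times\QQ^k.
\]
Consider the systems consisting of some of the equations $\ell_i=v_i$ and, for each $j$, at most two of the equations
\begin{equation}\label{threelines}
x_j-y_j=s_j-t_j,\qquad x_j=s_j,\qquad y_j=t_j.
\end{equation}
We call $\fV$ \emph{generic} if, whenever such a system has a solution in the span of a cone of $Y$, its left-hand sides are linearly independent on that cone. The right-hand sides are independent linear forms in $\fV$, so this holds outside finitely many hyperplanes.

The \emph{tripod} $\Theta_j\subseteq\RR^2$ is the union of the three half-lines from $(s_j,t_j)$ in the directions $(1,1)$, $(0,1)$ and $(1,0)$. We give them the signs $+1,-1,-1$ and the linear forms $x_j-y_j$, $x_j$, $y_j$, respectively.

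Let $\fV$ be generic, let $I\subseteq J$, and let $\kappa$ be a cone of $Y$ of dimension $|I|+k$, with lattice $N_\kappa$. Consider the points $w\in\kappa$ such that
\begin{enumerate}
\item[(i)] $\ell_i(w)=v_i$ for all $i$;
\item[(ii)] $(x_j(w),y_j(w))\in\Theta_j$ for $j\in I$;
\item[(iii)] $x_j(w)<s_j$ or $y_j(w)<t_j$ for $j\notin I$.
\end{enumerate}
By genericity there are finitely many, they lie in the interior of $\kappa$, and the point in (ii) lies on exactly one half-line. Let $\epsilon_j$ and $g_j$ be the sign and the linear form of that half-line. Define
\[
m_{\kappa,I}=\sum_w\Big(\prod_{j\in I}\epsilon_j\Big)\cdot\Big|\det\big((g_j)_{j\in I},\ell_1,\dots,\ell_k:\ N_\kappa\to\ZZ^{|I|+k}\big)\Big|.
\]
If $\dim\kappa\ne|I|+k$, put $m_{\kappa,I}=0$.
\end{definition}

For an irreducible closed stratum $T\subseteq Y$, let $\kappa(T)$ be the cone at its geometric generic point. If $m_{\kappa(T),I}\neq0$, then $T$ maps into $D_I\times D_I$, by (ii).

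\begin{proposition}\label{FS}
For a generic displacement vector,
\[
[\ol{Z^1}]=\sum_T\sum_{I\subseteq J}m_{\kappa(T),I}\,\Delta_I^![T]\qquad\text{in }A_*(Y_\Delta).
\]
\end{proposition}

We first describe the logarithmic diagonal. Let $(U\times U)^\sim$ be the fiber product of the blowups of $U\times U$ along the $D_j\times D_j$. It is smooth, with exceptional divisors $\mu_j=\min(x_j,y_j)$. The diagonal lifts to a strict closed embedding $\wt\Delta:U\to(U\times U)^\sim$. Write $\mu_I\cdot\alpha$ for the refined intersection of a class $\alpha$ with the divisors $\mu_j$, $j\in I$. It lies over $D_I\times D_I$.

\begin{lemma}\label{logdiagonal}
For a stack $F$ over $(U\times U)^\sim$ and $\alpha\in A_*(F)$,
\[
\wt\Delta^!\alpha=\sum_{I\subseteq J}(-1)^{|I|}\Delta_I^!(\mu_I\cdot\alpha)\qquad\text{in }A_*(F_\Delta).
\]
\end{lemma}

\begin{proof}
The class $\alpha$ is the Gysin pullback of $\alpha\times[(U\times U)^\sim]$ along the diagonal of the smooth variety $(U\times U)^\sim$. Both sides commute with this pullback and with exterior products. So we may assume $F=(U\times U)^\sim$ and $\alpha=[F]$.

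Let $P\to U\times U$ be the fiber product of the bundles $\PP(\cO(x_j)\oplus\cO(y_j))$, with homogeneous coordinates $(u_j:u_j')$. Let $\xi_j,\xi_j'$ be the equations of $x_j,y_j$. Then $F\subseteq P$ is the transverse intersection of the divisors $B_j=\{u_j\xi_j'=u_j'\xi_j\}$. The cycle $\mu_I\cdot[F]$ is the transverse intersection of $P|_{D_I\times D_I}$ with the $B_j$ for $j\notin I$. On $P_\Delta=U\times(\PP^1)^J$, the divisor $B_j$ restricts to $H_j+D_j$, where $H_j=\{u_j=u_j'\}$. Since Gysin maps commute,
\[
\Delta_I^!(\mu_I\cdot[F])=\prod_{j\in I}D_j\cdot\prod_{j\notin I}(H_j+D_j),
\]
and the right-hand side is a proper intersection in $P_\Delta$. The alternating sum of these cycles is $\prod_jH_j=[\wt\Delta(U)]$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{FS}}]
Scaling $\fV$ does not change the $m_{\kappa,I}$, so we assume that $\fV$ is integral. All projections to $Y$ are denoted by $\pi$.

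\emph{Step 1. The class before displacement.}
Let $Y_1\to Y$ be the subdivision along the hyperplanes $x_j=y_j$ and $\ell_i=0$. It is log smooth over $(U\times U)^\sim$. Since $\wt\Delta$ is strict, its preimage $Z_1\subseteq Y_1$ is a log modification of $Z$. Hence $Z_1$ is reduced with dense interior, and has codimension $\dim U$. As $Y_1$ is Cohen--Macaulay, $\wt\Delta^![Y_1]=[Z_1]$.

Each $\chi_i$ defines a log morphism from $Z_1$ to the toric $\PP^1$, and the preimage of $0$ is the divisor $\max(0,\ell_i)$. By Setting \ref{setting}, the resulting morphism $Z_1\to(\PP^1)^k$ is log smooth. Its fiber over $(1,\dots,1)$ is therefore reduced of codimension $k$, with dense interior $Z^1$. Together with Lemma \ref{logdiagonal}, this gives
\begin{equation}\label{before}
[\ol{Z^1}]=\pi_*\sum_I(-1)^{|I|}\prod_{i=1}^kc_1(\max(0,\ell_i))\cap\Delta_I^!(\mu_I\cdot[Y_1]).
\end{equation}

\emph{Step 2. Displacement.}
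Give $\mathbb A^1$ its toric log structure, with tropical coordinate $q$. Let $\cY\to Y\times\mathbb A^1$ be the subdivision along the hyperplanes
\[
x_j-y_j=(s_j-t_j)q,\qquad x_j=s_jq,\qquad y_j=t_jq,\qquad \ell_i=v_iq.
\]
It carries the effective Cartier divisors
\[
\varphi_j=\max\big(0,\min(x_j-s_jq,\ y_j-t_jq)\big),\qquad \psi_i=\max(0,\ell_i-v_iq).
\]
Since $\varphi_j\le\min(x_j,y_j)$, the divisor $\varphi_j$ lies over $D_j\times D_j$. So we can define the operator
\[
\Phi(\alpha)=\sum_I(-1)^{|I|}\prod_{i=1}^kc_1(\psi_i)\cap\Delta_I^!(\varphi_I\cdot\alpha).
\]
The pushforward of $\Phi[\cY]$ to $Y_\Delta\times\mathbb A^1$ has the same restriction to the fibers over $1$ and $0$. Over $1$ we obtain \eqref{before}. Hence
\begin{equation}\label{after}
[\ol{Z^1}]=\sum_Fq_F\,\pi_*\Phi[F],
\end{equation}
where $F$ runs over the components of the fiber of $\cY$ over $0$, with multiplicities $q_F$.

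\emph{Step 3. The contribution of a component.}
Let $T=\pi(F)$, $\kappa=\kappa(T)$ and $n=\dim\kappa$. The component $F$ comes from a ray of the subdivision, spanned by a point $(w,1)$ with $w$ in the interior of $\kappa$. Put
\[
I(w)=\{j: x_j(w)\ge s_j\text{ and }y_j(w)\ge t_j\}.
\]
If $j\notin I(w)$, then $\varphi_j$ vanishes on all cones containing the ray, so the divisor $\varphi_j$ misses $F$. Thus only subsets $I\subseteq I(w)$ contribute to $\Phi[F]$. Since $s_j,t_j>0$, the stack $F$ maps into $D_{I(w)}\times D_{I(w)}$. For classes on $F$, the excess intersection formula gives
\[
\Delta_I^!=\prod_{j\in I(w)\smallsetminus I}c_1(x_j)\cap\Delta^!_{I(w)}.
\]
Summing over $I$, we find
\[
\Phi[F]=\Delta^!_{I(w)}(\theta\cap[F]),\qquad
\theta=\prod_{j\in I(w)}c_1(x_j-\varphi_j)\prod_{i=1}^kc_1(\psi_i).
\]

The line bundles of $q$, $x_j-y_j$ and $\ell_i$ are trivial on $F_\Delta$. If $j\in I(w)$ and $(x_j(w),y_j(w))\notin\Theta_j$, then near $F$ the function $x_j-\varphi_j$ equals $s_jq$ or $x_j-y_j+t_jq$. If $\ell_i(w)\ne v_i$, then near $F$ the function $\psi_i$ equals $0$ or $\ell_i-v_iq$. In either case $\Phi[F]=0$.

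We may therefore assume that $w$ satisfies (i)--(iii) for $I=I(w)$. Genericity gives $n\ge|I(w)|+k$. The generic fiber of $F\to T$ has dimension $n$, so $\pi_*(\theta\cap[F])$ is a class on $T$ of dimension $\dim T+n-|I(w)|-k$. It vanishes unless $n=|I(w)|+k$, that is, unless $w$ is one of the points counted by $m_{\kappa,I(w)}$. Conversely, each such point is the transverse intersection of $n$ of our hyperplanes, and so gives a ray of the subdivision.

\emph{Step 4. The multiplicity.}
Over the geometric generic point of $T$, the ray through $(w,1)$ contributes a complete toric variety with lattice
\[
N'=(N_\kappa\oplus\ZZ)/\ZZ(q_Fw,q_F).
\]
Near this ray, and modulo $x_j,y_j,q$, we have
\[
x_j-\varphi_j\equiv\epsilon_j\max\big(0,\ g_j-g_j(w)q\big).
\]
On the vertical and horizontal half-lines this is immediate. On the diagonal one it follows from $\min(x,y)=x-\max(0,x-y)$. The line bundles of $x_j,y_j,q$ are trivial on the fiber.

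The $n$ characters $g_j-g_j(w)q$ and $\ell_i-v_iq$ define a morphism from the toric variety to $(\PP^1)^n$. The degree of $\theta$ is $\prod\epsilon_j$ times the degree of this morphism, which is the absolute value of their determinant on $N'$. The lattice $N_\kappa$ has index $q_F$ in $N'$. So $q_F\deg\theta$ is the term of $w$ in $m_{\kappa,I(w)}$. Substituting in \eqref{after} proves the proposition.
\end{proof}

\section{Proof of the splitting formula}\label{proof}

We return to the stack $Y$ of Section \ref{background}, under Assumption \ref{assumption}.

\subsection{Models of the gluing strata}

\begin{definition}
A \emph{model} of a toroidal variety $V$ is a resolution $V'\to V$, a smooth toroidal variety $U$, and a log modification
\[
V'\longrightarrow\PP(\cO\oplus L_1)\times_U\dots\times_U\PP(\cO\oplus L_c)
\]
for some $c\geq 0$ and line bundles $L_1,\dots,L_c$ on $U$. The boundary of the target consists of the zero and infinity sections and the preimage of the boundary of $U$.
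\end{definition}

Every $V$ has a model with $c=0$ and $U=V'$, and this suffices for Theorem \ref{main}. A toric variety bundle has a model in which $U$ is its base.

Fix a model $(V_p',U_p)$ of each gluing stratum, and put $M_p=\ZZ^{c_p}\oplus M_{\sigma(p)}$. To $\lambda\in M_p$ we attach sections $f_\lambda\in\Gamma(X,\ol\cM_X^{\gp})$ and $d_\lambda\in\Gamma(V_p',\ol\cM^{\gp}_{V_p'})$, a $\GG_m$-torsor $L_\lambda$ on $U_p$, and an isomorphism
\begin{equation}\label{descent}
\cL_{f_\lambda}\otimes\cL_{d_\lambda}\cong L_\lambda\qquad\text{on }V_p'.
\end{equation}
We do this on a basis and extend additively.
\begin{itemize}
\item For a basis vector of $\ZZ^{c_p}$, take $f_\lambda=0$. Take for $d_\lambda$ the divisor of the corresponding fiber coordinate, which also provides \eqref{descent}.
\item For a basis vector of $M_{\sigma(p)}$, take any global lift $f_\lambda$. Since $\Pic U_p\to\Pic V_p^\circ$ is surjective, suitable $d_\lambda$ and $L_\lambda$ exist.
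\item If $p$ lies on a cycle, choose the basis of $M_{\sigma(p)}$ to contain a basis of $M_B$. On $M_B$, take $d_\lambda=0$ and $L_\lambda$ trivial, with $f_\lambda$ and \eqref{descent} given by $M_B\to\Gamma(X,\cM_X^{\gp})$.
\end{itemize}

Let $G_\bS$ be the graph with vertices $1,\dots,r$ and edges $\bS$. Its cycle group $H_1(G_\bS,M_B)$ involves only edges that lie on cycles, and it is a direct summand of $\bigoplus_pM_p$. Define the lattices
\[
\Lambda=\Big(\bigoplus_{p\in\bS}M_p\Big)\Big/H_1(G_\bS,M_B),\qquad \Lambda_{\fib}=\bigoplus_{p\in\bS}\ZZ^{c_p}\subseteq\Lambda .
\]
For $\lambda=(\lambda_p)$, consider the piecewise linear function
\[
\ell_\lambda=\sum_{p\in\bS}(\ev_{p^+}^*-\ev_{p^-}^*)(f_{\lambda_p}+d_{\lambda_p})
\]
on the cones $\wt\brho$. It vanishes for $\lambda\in H_1(G_\bS,M_B)$, because all evaluation maps of $\btau_i$ lie over the same map to $B$. On $\wt\btau_{\spl}$ the terms $d_{\lambda_p}$ vanish. Restriction to this face gives a homomorphism
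\[
e:\Lambda\longrightarrow\wt Q^{\gp},
\]
where $\wt Q$ is the monoid dual to $\wt\btau_{\spl}$. Put
\[
\Lambda'=\ker e,\qquad k=\rank\Lambda',\qquad m_\btau=|(\coker e)_{\mathrm{tors}}|.
\]
Note that $\Lambda_{\fib}\subseteq\Lambda'$.

Let $Y'\to Y$ be any projective log modification on which each $\ev_{p^\pm}$ lifts to $V_p'$. Put $U=\prod_pU_p$, and let $a,b:Y'\to U$ be the evaluations at the legs $p^+$ and $p^-$. For $\lambda\in\Lambda'$, the function $\ell_\lambda$ is a section of $\ol\cM^{\gp}_{Y'}$. By \eqref{descent}, its torsor is $\bigotimes_pa^*L_{\lambda_p}\otimes b^*L_{\lambda_p}^{-1}$. It therefore has a canonical trivialization over $Y'_\Delta$, namely
\begin{equation}\label{chi}
\chi^\lambda=\prod_{p\in\bS}\ev_{p^+}^\flat(m_p)\big/\ev_{p^-}^\flat(m_p),
\end{equation}
where $m_p$ is any local section of $L_{\lambda_p}$. For $\lambda\in H_1(G_\bS,M_B)$ the factors of \eqref{chi} cancel, so $\chi^\lambda$ is well defined.

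\begin{lemma}\label{verify}
The morphism $(a,b):Y'\to U\times U$, with the $\ell_\lambda$ and $\chi^\lambda$ for $\lambda$ in a basis of $\Lambda'$, satisfies Setting \ref{setting}.
\end{lemma}

\begin{proof}
By Lemma \ref{logsmooth}, $Y'$ is log smooth over $\prod_pV_p'\times V_p'$, and hence over $U\times U$. Suppose that $d\log\chi^\lambda$ vanishes at a point of $Z=Y'\times_{U\times U}U$ for some $\lambda\in\Lambda'\otimes\CC$.

The vector fields of Lemma \ref{action} lift to $Y'$ and to $Z$, and locally to a smooth chart of $Z$. By \eqref{chi}, for integral $\lambda$ the section $\chi^\lambda$ has weight
\[
g\longmapsto\prod_p(g_{p^+}/g_{p^-})(\ol\lambda_p),
\]
where $\ol\lambda_p$ is the image of $\lambda_p$ in $M_{\sigma(p)}$. The character group of $\TT_i$ is the quotient of $\bigoplus_hM_{\sigma(h)}$ by the tuples in $M_B$ with sum zero. So the weight is trivial exactly when $(\ol\lambda_p)\in H_1(G_\bS,M_B)$. In other words, $\Lambda/\Lambda_{\fib}$ injects into the character group of $\TT$. Pairing $d\log\chi^\lambda$ with the vector fields now shows that $\lambda\in\Lambda_{\fib}\otimes\CC$.

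For $\lambda\in\Lambda_{\fib}$, the $\chi^\lambda$ are the monomials in the ratios of fiber coordinates on $\prod_pV_p'\times_{U_p}V_p'$. The logarithmic differentials of these ratios are independent at every point, and $Z$ is log smooth over this variety. Hence $\lambda=0$.
\end{proof}

\subsection{The glued cycle}
Let $Z^1\subseteq Y^\circ$ be as in Setting \ref{setting}. The count in the next lemma is the one in \cite{Gr}, and we include a proof.

\begin{lemma}\label{glued}
The morphism $\delta'$ maps a dense open substack of $\fM^{\ev}_\btau$ onto $Z^1$ with degree $m_\btau$.
\end{lemma}

\begin{proof}
The maps of type exactly $\btau$ are dense in $\fM_\btau^{\ev}$ and lie over $Y^\circ$. So it suffices to compute \eqref{fiberproduct} over $Y^\circ$, where $\wt Y$ has constant characteristic monoid $\wt Q$.

The equations $a=b$ and $\chi^\lambda=1$ for $\lambda\in\Lambda_{\fib}$ cut out the locus $R\subseteq Y^\circ$ where the underlying maps of $\ev_{p^+}$ and $\ev_{p^-}$ agree for all $p$. On $R$, formula \eqref{chi} defines a section $\chi^\lambda$ of $\cM^{\gp}_{\wt Y}$ lifting $e(\lambda)$ for every $\lambda\in\Lambda$. These sections are the ratios of the two maps of log structures. Thus \eqref{fiberproduct} represents the fs log schemes over $R$ on which all $\chi^\lambda$ equal $1$.

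For $\lambda\in\Lambda'$ the $\chi^\lambda$ are units, and these conditions cut out $Z^1$. On $Z^1$, the map $\lambda\mapsto\chi^\lambda$ factors through $e(\Lambda)$. Units have roots \'etale locally, so this map extends \'etale locally to $\wt Q^{\gp}$ and gives a chart. In this chart, \eqref{fiberproduct} is the product of $Z^1$ with the fiber of
\[
\Spec\CC[Q']\longrightarrow\Spec\CC[\wt Q]
\]
over the origin. Here $Q'$ is the saturation of the image of $\wt Q$ in $\coker e$.

Cut a tropical map of type $\btau$ at the midpoints of the edges in $\bS$. This gives an interior point of $\wt\btau_{\spl}$ on which $e(\Lambda)$ vanishes. Hence no nonzero element of $\wt Q$ becomes a unit in $Q'$. Every non-torsion element of $Q'$ has a multiple in the image of $\wt Q\smallsetminus\{0\}$. So the reduced fiber is $\Spec\CC[(\coker e)_{\mathrm{tors}}]$, which consists of $m_\btau$ points.
\end{proof}

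Combining Theorem \ref{recall}(1), Lemmas \ref{verify} and \ref{glued}, and Proposition \ref{FS}, we obtain a closed formula for arbitrary gluing strata.

\begin{theorem}\label{generalclosed}
Let $\fV$ be generic for $Y'$, and let $\pi$ denote the projection to $\prod_i\sM_{\btau_i}$. In Chow groups,
\[
\delta_*[\sM_\btau]^{\virt}=m_\btau\sum_{T}\sum_{I\subseteq J}m_{\kappa(T),I}\ \pi_*\Delta_I^!\,\varepsilon^![T],
\]
where $T$ runs over the irreducible closed strata of $Y'$.
\end{theorem}

To pass from $Y'$ to $Y$ we use the following fact, which is read off from a toric chart. The modification $Y'$ subdivides each cone $C_\brho$. Let $T_0\subseteq Y$ be a stratum of type $\brho$.
\begin{itemize}
\item[$(*)$] The strata $T$ of $Y'$ with image $T_0$ come from the cones $\kappa$ that meet the interior of $C_\brho$. The generic fiber of $T\to T_0$ has dimension $\dim C_\brho-\dim\kappa$. If this is zero, the degree of $T\to T_0$ is the number of maximal cones in $C_\brho$ that belong to $T$.
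\end{itemize}

\begin{proof}[\textbf{Proof of Theorem \ref{closed}}]
Choose models whose bases are the given $U_p$. Then $a$ and $b$ are defined on $Y$, so $\Delta_I^!$ commutes with pushforward along $Y'\to Y$. By $(*)$ and Theorem \ref{recall}(3), Theorem \ref{generalclosed} becomes \eqref{closedeq} with
\begin{equation}\label{typemult}
m_{\brho,I}=m_\btau\sum_{\kappa\subseteq C_\brho\text{ maximal}}m_{\kappa,I}.
\end{equation}

Now let all $U_p$ be points, so that $J=\varnothing$. Every line bundle on the toric variety $V_p$ comes from a Cartier divisor supported on the boundary. Hence the $d_\lambda$ are pulled back from $V_p$, and $M_p=\Gamma(V_p,\cM_X^{\gp}|_{V_p})/\CC^*$ is the dual of the lattice $N_p$ of \cite{Wu}. The functions $\ell_\lambda$ form a linear map $\wt\brho\to\Hom(\Lambda,\RR)\subseteq\prod_pN_{p,\RR}$, which is Wu's map $\varepsilon_\brho$.

Lift $(v_i)\in\Hom(\Lambda',\QQ)$ to $v\in\Hom(\Lambda,\QQ)$. The image of $\wt\btau_{\spl}$ is the linear space $(\Lambda')^\perp$, since an interior point maps to zero. So $m_{\brho,\varnothing}\neq0$ exactly when $\dim C_\brho=k$ and $v\in\varepsilon_\brho(\wt\brho)$. The first condition is Wu's dimension condition, because
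\[
\rank\Lambda=\sum_p\rank N_p-(|\bS|-r+1)\rank M_B .
\]
Finally, the image of the lattice of $\wt\btau_{\spl}$ has index $m_\btau$ in the lattice $(\Lambda')^\perp$. By the snake lemma, \eqref{typemult} is the index of the image of the lattice of $\wt\brho$ in its saturation $\Hom(\Lambda,\ZZ)$. This is Wu's multiplicity.
\end{proof}

\subsection{Reduction to pure insertions}\label{reduction}
Theorem \ref{main}(1) is the case $\bP=\varnothing$, $\beta=1$ of the following.

\begin{theorem}\label{withinsertions}
Let $\bP$ be a set of legs of $\btau$, and fix a complete insertion system on $V_h$ for each $h\in\bH\sqcup\bP$. Let $\beta$ be a cohomology class on a resolution of $\prod_{h\in\bP}V_h$. Then
\[
\delta_*\langle\btau;\beta\rangle=\sum_{\brho\in\cT}\frac1{|\Aut\brho|}\,j_{\brho*}\langle\brho;c_\brho\rangle,
\qquad c_\brho\in\bigotimes_{h\in\bH\sqcup\bP}K_{\sigma_\brho(h)},
\]
with $c_\brho$ given by \eqref{recursion} and \eqref{coefficient}.
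\end{theorem}

\begin{proof}
\emph{Step 1. A resolution of the evaluation space.}
Let $W=\prod_{h\in\bH\sqcup\bP}V_h$. Choose a resolution $W'\to W$ that maps to the models $V_p'$ at each leg $p^\pm$, and to the resolution carrying $\beta$. We also require that, whenever the interior of a closed stratum $E\subseteq W'$ lies over $\prod_hV^\circ_{\sigma_h}$, the morphism $E\to\prod_hV_{\sigma_h}$ lifts to $\prod_h\wh V_{\sigma_h}$.

This can be arranged. For a face $\sigma$ of a cone $\omega$ of $W$, the resolutions $\wh V_{\sigma_h}$ subdivide $\omega/\sigma$. The preimages of the walls lie in finitely many rational hyperplanes of $\omega$. Each hyperplane is the zero set of a global section of $\ol\cM_W^{\gp}$. Subdivide $W$ along all these sections, refine further to meet the other requirements, and resolve.

For $E$ as above, let $z$ run over the boundary components of $W'$ that do not contain $E$, viewed as conewise linear functions. Let $i_z:E_z\to E$ be the smooth divisor cut out by $z$. The interior $E^\circ$ is a torus torsor over $\prod_hV_{\sigma_h}^\circ$. By completeness and Lemma \ref{pure}(2),(3), the space $\bigotimes_hK_{\sigma_h}$ surjects onto $PH^*(E^\circ)$. By Lemma \ref{pure}(1), we can therefore choose maps $P:H^*(E)\to\bigotimes_hK_{\sigma_h}$ and $R_z:H^*(E)\to H^*(E_z)$ such that
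\begin{equation}\label{decompose}
\gamma=(P\gamma)|_E+\sum_zi_{z*}R_z\gamma\qquad\text{for all }\gamma\in H^*(E).
\end{equation}
Their linearity will not be used.

\emph{Step 2. Exchanging insertions for strata.}
Take $Y'=Y\times_WW'$ and a displacement vector generic for $Y'$. For a stratum $T\subseteq Y'$ with cone $\kappa$, let $E_\kappa$ be the closed stratum of $W'$ whose interior contains the image of the generic point of $T$. For $\gamma\in H^*(E_\kappa)$, put
\[
\langle T;\gamma\rangle=\pi_*\big(\ev^*\gamma\cap\varepsilon^![T]\big)\in H_*\Big(\prod_i\sM_{\btau_i}\Big).
\]
The class $\langle\btau;\beta\rangle$ can be computed on the closure of the interior in $\fM^{\ev}_\btau\times_YY'$, where the fiber product is that of underlying stacks. By Lemma \ref{glued}, this closure pushes forward to $m_\btau[\ol{Z^1}]$ in $Y'$. So Proposition \ref{FS} gives
\begin{equation}\label{initial}
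\delta_*\langle\btau;\beta\rangle=\sum_T\langle T;\gamma^0_{\kappa(T)}\rangle,\qquad
\gamma^0_\kappa=m_\btau\sum_{I\subseteq J}m_{\kappa,I}\,(\beta\cup[\Delta_I])|_{E_\kappa}.
\end{equation}
Here $[\Delta_I]\in H^*(D_I\times D_I)$, and $E_\kappa$ maps into $D_I\times D_I$ whenever $m_{\kappa,I}\ne0$.

Let $T'$ be a stratum, and let $z$ be a boundary component of $W'$ not containing $E_{\kappa(T')}$. Then $z$ restricts to a Cartier divisor on $T'$, supported on strata $T$ of codimension one. In a toric chart at the generic point of $T$, the branches of $T'$ correspond to the facets $\kappa'$ of $\kappa=\kappa(T)$ that belong to $T'$. The order of $z$ on such a branch is $z(n_{\kappa/\kappa'})$, where $n_{\kappa/\kappa'}$ is the primitive generator of the ray $\kappa/\kappa'$. Therefore
\begin{equation}\label{exchange}
\langle T';i_{z*}\gamma\rangle=\sum_T\ \sum_{\kappa'}z(n_{\kappa/\kappa'})\,\langle T;\gamma|_{E_\kappa}\rangle,
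\end{equation}
where the inner sum runs over those facets.

Define $\gamma_\kappa\in H^*(E_\kappa)$ by induction on $\dim\kappa$:
\begin{equation}\label{recursion}
\gamma_\kappa=\gamma_\kappa^0+\sum_{\kappa'\text{ facet of }\kappa}\ \sum_{z|_{\kappa'}=0}z(n_{\kappa/\kappa'})\,(R_z\gamma_{\kappa'})|_{E_\kappa}.
\end{equation}
The restriction makes sense whenever its coefficient is nonzero, since then $E_\kappa\subseteq(E_{\kappa'})_z$. By \eqref{exchange} and \eqref{decompose},
\[
\sum_T\langle T;\gamma_{\kappa(T)}-\gamma^0_{\kappa(T)}\rangle
=\sum_{T'}\sum_z\langle T';i_{z*}R_z\gamma_{\kappa(T')}\rangle
=\sum_{T'}\langle T';\gamma_{\kappa(T')}-P\gamma_{\kappa(T')}\rangle .
\]
All sums are finite. Comparing with \eqref{initial}, we get
\begin{equation}\label{pureformula}
\delta_*\langle\btau;\beta\rangle=\sum_T\langle T;P\gamma_{\kappa(T)}\rangle.
\end{equation}

\emph{Step 3. Descent to $Y$.}
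Let $T$ have image $T_0\subseteq Y$, of type $\brho$. Then $P\gamma_{\kappa(T)}$ lies in $\bigotimes_hK_{\sigma_\brho(h)}$. Let $\wh T_0\subseteq T_0\times\prod_h\wh V_{\sigma_\brho(h)}$ be the closure of the graph of the evaluation map. By Step 1, the morphism $T\to T_0$ factors through $\wh T_0$, and the insertion is pulled back from $\wh T_0$. By the projection formula and $(*)$, only the maximal cones in $C_\brho$ contribute to \eqref{pureformula}. Their total contribution is $\varepsilon^![\wh T_0]$ capped with
\begin{equation}\label{coefficient}
c_\brho=\sum_{\kappa\subseteq C_\brho\text{ maximal}}P\gamma_\kappa .
\end{equation}
The recursion \eqref{recursion} involves only the faces of $\kappa$, the functions $\ell_\lambda$ and the tropical map to $W'$. So $c_\brho$ depends only on the tropical data stated in Theorem \ref{main}, and it is the same for all strata $T_0$ of type $\brho$. By Theorem \ref{recall}(3), the sum over these strata is $|\Aut\brho|^{-1}j_{\brho*}\langle\brho;c_\brho\rangle$.
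\end{proof}

\section{Necessity of the pure insertions}\label{necessity}

\subsection{A test target}

\begin{proof}[\textbf{Proof of Theorem \ref{main}(2)}]
Replacing $V$ by a closed stratum, we may assume that the space $K$ attached to $V$ itself does not surject onto $PH^*(V^\circ)$. Let $V'\to V$ be a resolution given by the log blowup of an ideal $\cI$.

Let $B$ be the standard log point. Let $C\to B$ be the log smooth curve with two rational components $C_1,C_2$, one node with smoothing parameter the generator of $Q_B$, and one marked point $\infty_i$ on each $C_i$. Let $z\in\Gamma(C,\ol\cM_C)$ be the section defining $\infty_1+\infty_2$. Define $X$ to be the log blowup of $V\times C$ along the ideal $(\cI,z)$. It is projective, log smooth and integral over $B$, with Zariski log structure. The stalks of $\ol\cM^{\gp}_X$ are quotients of those of $\ol\cM^{\gp}_{V\times C}$, so they are generated by global sections.

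The blowup is an isomorphism over $V^\circ\times C$ and away from $z=0$. In particular, $V\times\{\text{node}\}$ is a closed stratum of $X$ isomorphic to $V$. Let $E_i\subseteq X$ be the closure of $V^\circ\times\{\infty_i\}$. On $E_i$ the function $z$ vanishes identically and $\cI$ does not. So near $E_i$ the principal ideal $(\cI,z)$ is generated by an element of $\cI$, and $E_i\to V$ lifts to $V'$.

Let $\btau$ be the type of the inclusion $\{x\}\times C\to X$, for $x\in V^\circ$, and split it at its only edge. Assumption \ref{assumption} holds, and the gluing stratum is $V$. Evaluation at $\infty_i$ gives proper morphisms $e_i:\sM_{\btau_i}\to V'$.

Every map in $\sM_\btau$ or $\sM_{\btau_i}$ lies over a single point of $V$, because its class pushes forward to zero. Let $\sM_\btau^\circ$ and $\sM^\circ_{\btau_1}$ be the open substacks of maps lying over $V^\circ$. They are proper over $V^\circ$. We need two facts about them.

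First, the bundle $T^{\log}_{X/B}$ is trivial on $\{x\}\times C$, and the domain curves have genus zero. So both stacks are unobstructed, and their virtual classes are their fundamental classes. The stacks $\fM_\btau$ and $\fM_{\btau_1}$ have dimension $-1$ by the dimension formula of \cite[\S3]{ACGS2}, since both types have genus zero, two legs and a one-dimensional basic cone. Hence $\sM_\btau^\circ$ and $\sM^\circ_{\btau_1}$ have pure dimension $\dim V$. Their classes push forward to multiples $n[V^\circ]$ and $n_1[V^\circ]$. We have $n>0$, because the curves $\{x\}\times C$ show that $\sM_\btau^\circ\to V^\circ$ is surjective.

Second, every map in $\sM^\circ_{\btau_1}$ has type exactly $\btau_1$. Indeed, its underlying stable map has degree one onto $\{x\}\times C_1$, and its two special points have distinct images. By stability it has no contracted component. Hence $\sM_{\brho_1}$ has no point over $V^\circ$ unless $\brho_1=\btau_1$.

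Suppose now that \eqref{maineq} holds. Push it forward by $e_1\times e_2$ and restrict to $V^\circ\times V'$. The left-hand side becomes $n[\Gamma]$, where $\Gamma$ is the graph of the inclusion $V^\circ\subseteq V'$. On the right-hand side only the terms with $\brho_1=\btau_1$ survive. For $\gamma\in K$, the class $e_{1*}\langle\btau_1;\gamma\rangle$ restricts to $n_1\gamma|_{V^\circ}$. Thus
\[
n[\Gamma]=\sum_\nu\gamma_\nu|_{V^\circ}\boxtimes\xi_\nu,\qquad\gamma_\nu\in K,\quad\xi_\nu\in H^*(V').
\]
Apply this correspondence to a class $\alpha\in H^*(V')$, using the proper projection to $V^\circ$. We find that $n\,\alpha|_{V^\circ}$ is a linear combination of the $\gamma_\nu|_{V^\circ}$. So $K$ surjects onto $PH^*(V^\circ)$, a contradiction.
\end{proof}

\subsection{Examples}

\begin{example}\label{threefold}
Let $S\to\PP^1$ be the rational elliptic surface defined by a pencil of plane cubics, spanned by a general cubic and the union of a smooth conic and a transverse line. Its fiber over $0$ consists of two smooth curves $A,A'$ meeting at two points $p_1,p_2$. Let $V$ be obtained from $S\times_{\PP^1}S$ by resolving the singularities outside the fiber over $0$, and take that fiber as boundary. Then $V$ is a toroidal variety. It has four ordinary double points $(p_i,p_j)$, each with local equation $xy=zw$. Here $x,y$ are equations of $A,A'$ on the first factor, and $z,w$ are equations of $A,A'$ on the second.

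We claim that $H^2(V)\to PH^2(V^\circ)$ is not surjective. Let $\wh V$ be the blowup of the four points. On the exceptional quadric over $(p_i,p_j)$, consider the rulings $l_{ij}=\{x=z=0\}$ and $l'_{ij}=\{x=w=0\}$. Define a linear form on $H^2(\wh V)$ by $\phi_{ij}(\alpha)=\alpha\cdot(l'_{ij}-l_{ij})$.

This form vanishes on $H^2(V)$ and on the exceptional quadrics. It equals $1$ on the strict transforms of $A\times A$ and $A'\times A'$, and $-1$ on those of $A\times A'$ and $A'\times A$. These values do not depend on $(i,j)$. So $\phi_{11}-\phi_{12}$ vanishes on $H^2(V)$ and on all boundary divisors.

The diagonal of $S$ is a divisor in $V$. It passes through $(p_1,p_1)$ as the plane $\{x=z,\ y=w\}$, and it misses $(p_1,p_2)$. Hence $\phi_{11}-\phi_{12}$ takes the value $-1$ on its strict transform. By Lemma \ref{pure}(1), its class in $PH^2(V^\circ)$ does not come from $H^2(V)$.
\end{example}

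\begin{proof}[\textbf{Proof of Corollary \ref{threecases}}]
The equivalences in (1) are Theorem \ref{main}. Suppose that all open strata are open subsets of affine spaces. Torus torsors over their products are trivial, so each $E^\circ$ in Section \ref{reduction} is also open in an affine space. Its integral Chow groups vanish in positive codimension. Thus \eqref{decompose} can be solved in integral Chow groups, and the recursion produces integers.

For (2), the decomposition theorem \cite{BBD} splits the direct image of the constant sheaf of $\wh V_\sigma$ into the intersection complex of $V_\sigma$ and a complex supported on the boundary. The second summand restricts to zero on $V_\sigma^\circ$. So $IH^*(V_\sigma)$ surjects onto $PH^*(V_\sigma^\circ)$.

If $V$ is simplicial, its closed strata have quotient singularities, and $H^*(V_\sigma)=IH^*(V_\sigma)$. This proves the first part of (3). The second part follows from Example \ref{threefold} and Theorem \ref{main}(2).
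\end{proof}

We end by explaining the last condition in Assumption \ref{assumption}.

\begin{example}\label{nonreduced}
Let $B$ be the standard log point, with parameter $t$. Take an elliptic fibration with a fiber of type $I_3$ at $s=0$, compose it with $t=s^2$, and let $X_+$ be the fiber over $t=0$. Let $X_-$ be a multiple fiber of type $2I_3$ of an elliptic surface. Both are integral and log smooth over $B$, and they have the same tropicalization. In both cases the reduced curve is a triangle $E$. The bundle $\cO(E)|_E$ is trivial for $X_+$ and has order two for $X_-$.

Let $\btau$ be the type of the identity map of $E$, and split it at one node. The gluing stratum is a point, and $\btau_1$ is a chain of three vertices. By stability, every map in $\sM_{\btau_1}$ has type exactly $\btau_1$. So a splitting formula can only read
\[
\delta_*[\sM_\btau]^{\virt}=m\,[\sM_{\btau_1}]^{\virt}.
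\]

For $X_+$ we must have $m\ne0$, since by \cite{ACGS1} the class $[\sM_\btau]^{\virt}$ computes the nonzero count of degree one covers of the nearby elliptic curves.

For $X_-$ the stack $\sM_\btau$ is empty. Indeed, the section of $\ol\cM_X$ defined by $E$ is $t/2$. Its pullback to a log curve comes from the base, so the pullback of $\cO(E)$ would be trivial. However, $\sM_{\btau_1}$ is nonempty: the chain lies in the \'etale double cover of $X_-$, on which $t$ is a square. It is also unobstructed, as the genus is zero and $T^{\log}_{X/B}$ has degree zero on each component. So $m=0$. Thus $m$ is not determined by tropical data.
\end{example}

\appendix
\section{Pure cohomology of open strata}\label{appendix}

The following facts are standard. The argument for (3) in Chow groups is the usual spreading argument; compare \cite{Bl,Ki}.

\begin{lemma}\label{pure}
\leavevmode
\begin{enumerate}
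\item If $E$ is a smooth toroidal variety, the kernel of $H^*(E)\to PH^*(E^\circ)$ is spanned by the Gysin images of the cohomology of the boundary components.
\item If $F\to S$ is a torsor under a split torus over a smooth quasi-projective variety, then $PH^*(S)\to PH^*(F)$ is surjective.
\item If $S_1,S_2$ are smooth and quasi-projective and $PH^*(S_1)$ is finite-dimensional, then $PH^*(S_1)\otimes PH^*(S_2)\to PH^*(S_1\times S_2)$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
In singular cohomology, $PH^n=W_nH^n$ by \cite[3.2.17]{De2}, so it does not depend on the compactification. Statement (1) is \cite[8.2.8]{De3} in singular cohomology, and the localization sequence in Chow groups.

For (2), embed $F$ as an open subset of a direct sum $F'$ of line bundles on $S$. Homotopy invariance gives $PH^*(S)=PH^*(F')$. A smooth compactification of $F'$ also compactifies $F$, so $PH^*(F')\to PH^*(F)$ is surjective.

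In singular cohomology, (3) is the K\"unneth formula for compactifications. In Chow groups, fix a cycle on $S_1\times S_2$. Choose a countable algebraically closed field $k_0\subseteq\CC$ over which the two varieties, this cycle and a finite set of generators of $A_*(S_1)$ are defined. Let $S'\subseteq S_{2,k_0}$ be a subvariety with function field $L$, and embed $L$ in $\CC$ over $k_0$. In the sequence
\[
A_*(S_{1,k_0})\longrightarrow A_*(S_{1,L})\longrightarrow A_*(S_{1,\CC}),
\]
the composite is surjective. The second map is injective with rational coefficients \cite[Appendix to Lecture 1]{Bl}. So the first map is surjective. Every cycle on $S_{1,k_0}\times S'$ is therefore equivalent to a product $\alpha\times[S']$ plus a cycle lying over a proper closed subset of $S'$. Induction on $\dim S'$ finishes the proof.
\end{proof}

\end{document}
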